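\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorema}{Theorem A (small subalgebras for products)}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{theoremc}{Theorem C}
\newtheorem*{corollarya}{Corollary A}
\newtheorem*{corollaryb}{Corollary B}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{discussion}[theorem]{Discussion}

\newcommand{\fr}{\operatorname{frac}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\wT}{\widetilde{T}}

\title[Small subalgebras for products]{Small Subalgebras for Products of\\ Polynomials of Bounded Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $r,d$ be positive integers. Let $T_1,\dots,T_m$ be polynomials or rational functions in $N$ variables over an algebraically closed field of characteristic $0$. Suppose that their irreducible factors have degree at most $d$ and that they generate a field of transcendence degree at most $r$. No bound is placed on $N$, on $m$, or on the degrees of the $T_i$. We show that there is a subalgebra $A$, generated by a regular sequence of forms whose length is bounded in terms of $r$ and $d$ alone, such that the factors not in $A$ can be replaced by independent indeterminates without changing the algebra $A[T_1,\dots,T_m]$. Thus all algebraic relations among the $T_i$, of whatever degree and length, come from a small subalgebra in the sense of Ananyan and Hochster. We prove the same for linear dependence among logarithmic $1$-forms. This gives uniform bounds for maps from complements of hypersurfaces to subvarieties of tori, and for vanishing cup products in their cohomology.
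\end{abstract}

\maketitle

\section{Introduction}

In this paper $K$ is an algebraically closed field of characteristic $0$, $R=K[x_1,\dots,x_N]$, and $Q$ is the fraction field of $R$. Ananyan and Hochster \cite{AH} settled Stillman's conjecture by proving that $n$ forms of degree at most $d$ always lie in a \emph{small} subalgebra of $R$, that is, one generated by a regular sequence whose length is bounded in terms of $n$ and $d$. We prove a theorem of this kind for arbitrarily many polynomials of arbitrary degree. All that we bound is the degree of their irreducible factors and the dimension of the algebra they generate.

A small subalgebra cannot be expected to contain such polynomials, as $x_1\cdots x_N$ shows. What it can do is account for all of their relations. Outside it, the irreducible factors behave like indeterminates, however many of them there are and however dependent they may be on one another.

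A \emph{prime sequence} is a regular sequence of forms of positive degree that generates a prime ideal. As in \cite{AH}, a regular sequence of such forms is an $\mathrm{R}_\eta$\emph{-sequence} if the quotient by each initial segment satisfies Serre's condition $\mathrm{R}_\eta$. We always take $\eta\geq1$, so that an $\mathrm{R}_\eta$-sequence is a prime sequence.

A $d$\emph{-product} is a nonzero element of $Q$ whose numerator and denominator are products of polynomials of degree at most $d$. Given $d$-products $T_1,\dots,T_m$, write
$$T_i=c_i\prod_{p\in P}p^{e_i(p)},\qquad c_i\in K^*,\quad e_i(p)\in\mathbb Z,$$
where $P$ consists of the irreducible factors that occur, one from each class of associates. If $A\subseteq R$ is a subalgebra, introduce an indeterminate $y_p$ for each $p\in P\setminus A$, and put
$$\wT_i=c_i\prod_{p\in P\cap A}p^{e_i(p)}\prod_{p\in P\setminus A}y_p^{e_i(p)}.$$

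The main results follow. Their proofs occupy \S\ref{proofs} and rest on \S\ref{prelim} and \S\ref{coincidences}. None of the functions in the statements depends on $K$ or $N$.

\begin{theorema}
There is a function $B(r,d,\eta)$ with the following property. Let $T_1,\dots,T_m$ be $d$-products such that $K(T_1,\dots,T_m)$ has transcendence degree at most $r$ over $K$. Then there is a subalgebra $A\subseteq R$, generated by an $\mathrm{R}_\eta$-sequence of at most $B(r,d,\eta)$ forms of degree at most $d$, such that the substitution $y_p\mapsto p$ is an isomorphism
$$A[\wT_1,\dots,\wT_m]\longrightarrow A[T_1,\dots,T_m].$$
\end{theorema}

So the $T_i$ generate a monomial algebra with coefficients in $\fr(A)$. In two natural situations this forces every factor into $A$.

\begin{corollarya}
With notation as in Theorem A, assume one of the following.
\begin{enumerate}[\rm(a)]
\item The closure of the image of $(T_1,\dots,T_m)$ in the torus $(K^*)^m$ has finite stabilizer under translation.
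\item The $T_i$ are polynomials with no common factor, $T_1+\cdots+T_m=0$, and no proper nonempty subsum is $0$.
\end{enumerate}
Then $P\subseteq A$. In particular, $P$ spans a vector space of dimension at most $\binom{B+d}{d}$, where $B=B(r,d,1)$.
\end{corollarya}

\begin{remark}
The closest earlier results concern a single linear relation with a bounded number of terms. Pereira and Yuzvinsky \cite{PY} showed that a pencil of forms with irreducible general member, three of whose members are products of linear forms, involves at most five variables after a linear change of coordinates. Part (a) extends the existence of such a bound to images of every dimension and factors of every degree.

Beecken, Mittmann and Saxena \cite{BMS} and Gupta \cite{Gu} conjectured that the transcendence degree of $P$ in (b) is bounded in terms of $m$ and $d$; the first of these papers asks for a polynomial bound. The published cases of boundedness are $d=1$ \cite{KSar,SS,BDWY}, $m=3$ \cite{PS,GOS2}, and $d=2$ \cite{GOSSS}. Boundedness in terms of $m$ and $d$ is the special case $r=m-1$ of (b).

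Theorem A does not follow from a bound of that type. Already two products of linear polynomials in one variable can have a minimal relation with arbitrarily many terms. Treating such a relation as a linear identity among monomials in the $T_i$ gives a bound that grows with the number of terms. Our bound does not depend on the relation at all.
\end{remark}

We deduce Theorem A from a statement that allows exponents in $K$. Let $P$ be a finite set of pairwise nonassociate irreducible polynomials of degree at most $d$. A \emph{logarithmic form} with poles in $P$ is a form $\sum_{p\in P}\lambda_p\,dp/p$ with $\lambda_p\in K$. If $W$ is a vector space of such forms, $W_A$ denotes the subspace of those with $\lambda_p=0$ for all $p\notin A$.

\begin{theoremb}
There is a function $B(r,d,\eta)$ with the following property. Let $W$ be a $K$-vector space of logarithmic forms with poles in $P$ whose $Q$-span in $\Omega_{Q/K}$ has dimension at most $r$. Then there is a subalgebra $A\subseteq R$, generated by an $\mathrm{R}_\eta$-sequence of at most $B(r,d,\eta)$ forms of degree at most $d$, such that the $Q$-span of $W$ in $\Omega_{Q/\fr(A)}$ has dimension $\dim_K W/W_A$.
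\end{theoremb}

\begin{corollaryb}
Let $K=\mathbb C$, and let $U\subseteq\mathbb C^N$ be the complement of the hypersurfaces $p=0$ for $p\in P$. Suppose that $k$ linearly independent classes in $H^1(U,\mathbb C)$ have cup product $0$. Then their span contains a nonzero class such that all $p$ along which it has nonzero residue lie in a subalgebra generated by a prime sequence of at most $B(k-1,d,1)$ forms of degree at most $d$.
\end{corollaryb}

For hyperplane arrangements such vanishing products were studied in \cite{CDFV}.

To carry out an induction we need a version on subvarieties. Let $X\subseteq\mathbb A^N_K$ be an irreducible variety, and fix $d$. A \emph{logarithmic form} on $X$ is a $K$-linear combination of forms $dp/p$, where each $p$ is a polynomial of degree at most $d$ that is not identically $0$ on $X$. A subfield of $K(X)$ has \emph{size} at most $n$ if it is generated over $K$ by the restrictions of at most $n$ polynomials of degree at most $d$.

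\begin{theoremc}
There is a function $C(k,n,d)$ with the following property. Let $X$ be an irreducible component of the zero set of at most $n$ polynomials of degree at most $d$, and let $L\subseteq K(X)$ have size at most $n$. Let $\omega_1,\dots,\omega_k$ be logarithmic forms on $X$ that are linearly dependent over $K(X)$ in $\Omega_{K(X)/L}$. Then some nontrivial $K$-linear combination of the $\omega_i$ is $0$ in $\Omega_{K(X)/L'}$, for a subfield $L'$ of size at most $C(k,n,d)$.
\end{theoremc}

\begin{remark}
Characteristic $0$ is needed, by an example of a well-known type (cf.\ \cite{KSax}). In characteristic $\ell$, let $V$ be the $\mathbb F_\ell$-span of $n$ variables. The polynomial $\Phi(x)=\prod_{v\in V}(x+v)$ is additive in $x$. The identity $\Phi(x)+\Phi(y)-\Phi(x+y)=0$ satisfies (b) of Corollary A with $r=2$ and $d=1$, and its factors span a space of dimension $n+2$.
\end{remark}

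\begin{remark}
Our argument uses an ultrafilter and gives no explicit value for $B$. Also, the theorems concern the algebra generated by the $T_i$, and Stillman's bound itself fails for the ideal they generate. Take $T_1=\prod_{i=1}^n x_i$, $T_2=\prod_{j=1}^n z_j$ and $T_3=\prod_{i\neq j}(x_i+z_j)$ with $n\geq 2$. Then $(T_1,T_2):T_3=\prod_i(x_i,z_i)$ has projective dimension $n$, so $R/(T_1,T_2,T_3)$ has projective dimension $n+2$.
\end{remark}

Here is an outline of the proof. Theorem C is proved by induction on $k$. A residue along a pole $f$ turns a dependence among $k$ forms into a dependence among $k-1$ forms on the hypersurface $f=0$. By induction, almost all poles of some combination of the forms must then cancel on that hypersurface, and so there are many triples of poles that meet in codimension two. The combination depends on $f$, and the sets of poles involved can have very different sizes. Theorem~\ref{key} overcomes these two difficulties. It produces so many linearly dependent triples that the fractional Sylvester--Gallai theorem of \cite{BDWY} applies.

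Several ingredients have precedents. The use of the Ananyan--Hochster subalgebras in Sylvester--Gallai problems is due to Oliveira and Sengupta \cite{OS}. Our passage to fibers corresponds to their general quotients, and factorization over the algebraic closure of a small subalgebra and reducible members of pencils both appear in \cite{GOS1,GOS2}. Ultraproducts were brought to the subject in \cite{ESS}. The logarithmic Jacobian of products of linear forms is used in \cite{ASSS}.

\section{Preliminary results}\label{prelim}

We first recall what we need from \cite{AH}, and show that the fibers of a prime sequence can be treated much like polynomial rings. The last three lemmas of the section concern pencils, residues and collinear triples.

A form has a $t$\emph{-collapse} if it is a sum of at most $t$ products of two forms of positive degree; this includes the form $0$. A list of forms of positive degree is $t$\emph{-strong} if no nontrivial linear combination of members of a common degree has a $t$-collapse.

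\begin{theorem}[Ananyan--Hochster]\label{AHthm}
Fix $n$, $d$ and $\eta$. The bounds below do not depend on $K$ or $N$.
\begin{enumerate}[\rm(a)]
\item There is a $t$ such that every $t$-strong list of at most $n$ forms of degree at most $d$ is a prime sequence.
\item Any $n$ forms of degree at most $d$ lie in a subalgebra generated by an $\mathrm{R}_\eta$-sequence of boundedly many forms of degree at most $d$.
\item If $G$ is a prime sequence, every prime ideal of $K[G]$ generates a prime ideal of $R$.
\end{enumerate}
\end{theorem}

These are Theorem A, Corollary B and Corollary 2.9 of \cite{AH}. Permutations and subsequences of prime sequences are prime sequences. Prime sequences and $t$-strong lists remain so over an algebraically closed extension of $K$, by the Nullstellensatz.

A \emph{fiber ring} is a ring $S=R/(G_1-c_1,\dots,G_s-c_s)$, where $G=(G_1,\dots,G_s)$ is a prime sequence and $c_i\in K$. We allow $s=0$. The \emph{degree} of an element of $S$ is the least degree of a representative. A list $H$ of forms is \emph{admissible} if $(G,H)$ is a prime sequence, and $K[H]$ then denotes the subalgebra of $S$ that it generates.

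\begin{lemma}\label{fiber}
Let $S$ be a fiber ring and let $H$ be admissible.
\begin{enumerate}[\rm(a)]
\item $S$ is a domain, degree is additive on products, and the units are the nonzero scalars.
\item $K[H]$ is a polynomial ring on $H$, and $S$ is free over it. On $K[H]$, degree is the weighted degree given by the degrees of the members of $H$.
\item Every prime of $K[H]$ generates a prime of $S$ of the same height. Every divisor in $S$ of a nonzero element of $K[H]$ lies in $K[H]$.
\item Let $f,g\in K[H]$ be nonconstant polynomials in disjoint subsets of $H$. Every $h\in(f,g)S$ can be written $h=\alpha g+\beta f$ with $\deg\alpha g\leq\deg h$ and $\deg\beta f\leq\deg h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $(G,H)$ is a regular sequence of forms, $R$ has a homogeneous basis $\{b_i\}$ over $K[G,H]$ that includes $1$. Hence $S=\bigoplus_iK[H]b_i$. Substituting $c$ for $G$ does not raise degrees, so the degree of $\sum\varphi_ib_i\in S$ is the maximum of the weighted degree of $\varphi_i$ plus $\deg b_i$. This proves (b). It also shows that the associated graded ring of $S$ is the domain $R/(G)$, which gives (a).

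The first assertion of (c) follows from Theorem~\ref{AHthm}(c), applied to $(G,H)$, and flatness. In particular irreducible elements of $K[H]$ are prime in $S$, which with (a) gives the second.

For (d), expansion in the basis $\{b_i\}$ reduces us to $h\in(f,g)K[H]$. The leading forms $f_0,g_0$ of $f,g$ are coprime. Suppose that $h=\alpha g+\beta f$ with $\alpha g$ and $\beta f$ of degree greater than $\deg h$. Then the leading forms of $\alpha$ and $\beta$ are $\gamma f_0$ and $-\gamma g_0$ for some $\gamma$. Replacing $\alpha,\beta$ by $\alpha-\gamma f,\ \beta+\gamma g$ lowers both degrees, and we repeat.
\end{proof}

\begin{remark}\label{basechange}
Let $H$ be admissible, and let $K[H]\to K'$ be a $K$-homomorphism to an algebraically closed field. Then $S'=S\otimes_{K[H]}K'$ is a fiber ring over $K'$ for the prime sequence $(G,H)$. If $(H,H')$ is admissible for $S$, then $H'$ is admissible for $S'$, and $K[H,H']$ maps into $K'[H']$.
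\end{remark}

\begin{lemma}\label{two}
Let $(H_0,H,H')$ be admissible and put $A=K[H_0]$. Let $f\in A[H]\setminus A$ and $g\in A[H']\setminus A$ be irreducible. There is a height two prime $Z$ of $S$ with $f,g\in Z$ and $Z\cap A=0$. Every such prime satisfies $Z\cap A[H]=fA[H]$ and $Z\cap A[H']=gA[H']$.
\end{lemma}

\begin{proof}
The minimal primes of $(f,g)$ in $A[H,H']$ have height two. By Lemma~\ref{fiber}(c), their extensions are exactly the height two primes of $S$ containing $f$ and $g$. Put $L=\fr(A)$. The minimal primes that meet $A$ in $0$ correspond to the minimal primes of
$$L[H]/(f)\otimes_L L[H']/(g).$$
By Gauss's lemma the two factors are domains containing $A[H]/(f)$ and $A[H']/(g)$ respectively. The tensor product is nonzero and free over each factor, so its minimal primes meet each factor in $0$.
\end{proof}

\begin{lemma}\label{pencil}
Let $g,h$ be nonassociate irreducible elements of the same degree $e$ in a polynomial ring over $K$ whose variables have positive integer weights. Up to scalars, the number of irreducible $f$ of degree less than $e$ that divide some $h-\alpha g$, $\alpha\in K$, is bounded in terms of $e$ and the list of weights.
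\end{lemma}

\begin{proof}
Homogenize with a new variable of weight $1$, obtaining irreducible forms $g^*,h^*$. If $f$ divides $h-\alpha g$, then $h^*-\alpha g^*$ is reducible. In the projective space of forms of degree $e$, the reducible forms are a finite union of images of products of projective spaces. They thus make up a closed set defined over $\mathbb Q$ by equations depending only on $e$ and the weights. This set does not contain $h^*$, so it meets the line through $g^*$ and $h^*$ in boundedly many points. Each gives at most $e$ choices of $f$.
\end{proof}

\begin{lemma}\label{residue}
Let $L\supseteq K$ be a field, and let $D$ be a discrete valuation ring that is a localization of a finitely generated $L$-algebra. Let $M$ be its fraction field, $v$ its valuation and $\kappa$ its residue field. For $\omega=\sum\lambda_j\,dp_j/p_j$ with $\lambda_j\in K$ and $p_j\in M^*$, put $\operatorname{res}\omega=\sum\lambda_jv(p_j)$.
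\begin{enumerate}[\rm(a)]
\item If $\omega=0$ in $\Omega_{M/L}$, then $\operatorname{res}\omega=0$.
\item Let $\omega_1,\dots,\omega_k$ be such forms, linearly dependent in $\Omega_{M/L}$. Suppose that $\operatorname{res}\omega_1\neq0$ and that $\omega_2,\dots,\omega_k$ involve only units $p_j$ of $D$. Then the images of $\omega_2,\dots,\omega_k$ in $\Omega_{\kappa/L}$ are linearly dependent.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pi$ be a uniformizer, and let $z_1,\dots,z_e\in D$ lift a transcendence basis of $\kappa$ over $L$. In characteristic $0$, the module $\Omega_{D/L}$ is free on $d\pi,dz_1,\dots,dz_e$. Let $\Theta\subseteq\Omega_{M/L}$ be the free $D$-module on $d\pi/\pi,dz_1,\dots,dz_e$, so that $\Theta/\pi\Theta=\kappa\oplus\Omega_{\kappa/L}$. If $p=\pi^{v(p)}u$, then $dp/p$ lies in $\Theta$ and has image $(v(p),d\bar u/\bar u)$. This proves (a).

For (b), scale a dependence so that its coefficients lie in $D$ but not all in $\pi D$, and reduce modulo $\pi$. The first component shows that the coefficient of $\omega_1$ reduces to $0$. The second component is then the required dependence.
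\end{proof}

The fractional Sylvester--Gallai theorem of Barak, Dvir, Wigderson and Yehudayoff \cite{BDWY} (see also \cite{DSW}) is the following. Let $\Pi$ be a finite subset of a complex affine space. Suppose that for every $x\in\Pi$, at least $\delta|\Pi|$ other points of $\Pi$ lie on lines through $x$ that contain three or more points of $\Pi$. Then $\Pi$ lies in an affine subspace of dimension at most $13/\delta^2$. The same holds in projective space over any field of characteristic $0$: embed a finitely generated field of definition in $\mathbb C$ and choose a chart containing $\Pi$. A standard pruning argument gives the form that we need.

\begin{lemma}\label{SG}
Let $\Pi$ be a set of at most $n$ points of a projective space over $K$. Let $\cT$ be a set of at least $\delta n^2$ ordered triples $(x,y,z)$ of distinct collinear points of $\Pi$. Suppose that each pair of points occurs as $(x,y)$ in at most $b$ triples and as $(x,z)$ in at most $b$ triples. Then some linear subspace of dimension at most $13(6b/\delta)^2$ contains at least $\delta n/2b$ points that occur as middle entries.
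\end{lemma}

\begin{proof}
As long as some point lies in fewer than $\delta n/2$ of the remaining triples, delete that point and those triples. At least $\delta n^2/2$ triples survive, so at least $\delta n/2b$ middle entries survive. A surviving point occupies one fixed position in at least $\delta n/6$ surviving triples. These contain at least $\delta n/6b$ other points: count second entries if the position is the first, and first entries otherwise. Now apply the theorem just quoted to the surviving points.
\end{proof}

\section{Producing a small subalgebra from coincidences in codimension two}\label{coincidences}

This section proves Theorem~\ref{key}, which is the combinatorial core of the paper. It will be applied to a hypothetical sequence of worse and worse counterexamples, so we begin by setting up a language for such sequences. The integer $d$ is fixed throughout.

\begin{discussion}\label{ultra}
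Fix a nonprincipal ultrafilter $\cU$ on $\mathbb N$. Every field, ring, element, set, subspace and map now stands for a sequence of such objects, with the index suppressed. In particular $K$ and $N$ vary with the index. A statement is \emph{true} if it holds for a set of indices in $\cU$. A \emph{constant} does not depend on the index, and a quantity is \emph{bounded} if it is at most a constant. Limits and the symbol $o(\cdot)$ are taken along $\cU$. The results of \S\ref{prelim} are applied index by index.

A subset $F'$ of a nonempty finite set $F$ is \emph{negligible} if $|F'|=o(|F|)$. Otherwise $|F'|\geq\delta|F|$ for some constant $\delta>0$. A property holds for \emph{almost all} elements if the set where it fails is negligible. We use this phrase only for properties defined index by index.

We shall use the following \emph{uniformity principle}. Let $\varphi$ be a nonnegative function on a finite set $E$, defined index by index. If $\varphi(g)$ is bounded for each $g\in E$, then $\max\varphi$ is bounded. If $\varphi(g)\to0$ for each $g\in E$, then $\max\varphi\to0$. To see this, choose at each index a $g$ where $\varphi$ is largest. It follows that a subset of $F\times E$ is negligible if its slice over each $g\in E$ is negligible in $F$.

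A \emph{family} is a list of boundedly many forms of degrees between $1$ and $d$. It is \emph{strong} if it is $t$-strong for every constant $t$. A strong family is a prime sequence by Theorem~\ref{AHthm}(a). The \emph{dimension sequence} of a family records its number of members of each degree, and we may regard it as constant. As in \cite{AH}, we well-order dimension sequences by comparing them at the largest degree where they differ.

A list $H$ is $t$\emph{-strong modulo} a list $J$ if no linear combination of members of $(J,H)$ of a common degree, in which some member of $H$ has nonzero coefficient, has a $t$-collapse. If $J$ is also $t$-strong, then so is $(J,H)$. If $H$ is not $t$-strong modulo $J$, then some member of $H$ lies in the algebra generated by $J$, the other members of $H$, and at most $2t$ forms of smaller degree. Replacing that member by those forms lowers the dimension sequence of $H$. We call this an \emph{exchange}.
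\end{discussion}

\begin{lemma}\label{regularize}
If $G$ is a strong family and $V$ is a family, there is a family $H$ such that $(G,H)$ is strong and $V\subseteq K[G,H]$.
\end{lemma}

\begin{proof}
Among families $H$ with $V\subseteq K[G,H]$, take one with least dimension sequence. No exchange modulo $G$ is possible for any constant $t$.
\end{proof}

A \emph{sunflower} on a finite set $F$ assigns to each $f\in F$ a list $H_f$, all with the same constant dimension sequence, in such a way that the following holds: for every family $J$ and every constant $t$, the list $H_f$ is $t$-strong modulo $J$ for almost all $f$.

\begin{lemma}\label{sunflower}
Let $G$ be a strong family and $F$ a nonempty finite set. For each $f\in F$, let $V_f$ be a list of forms of degrees between $1$ and $d$, with lengths bounded uniformly in $f$. Then there are a non-negligible set $F'\subseteq F$, a strong family $(G,H)$ and a sunflower $(H_f)_{f\in F'}$ such that $V_f\subseteq K[G,H,H_f]$ for all $f\in F'$.
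\end{lemma}

\begin{proof}
Consider all choices of a non-negligible set $F'$, a family $J_0$, and lists $H_f$ $(f\in F')$ with a common constant dimension sequence, such that $V_f\subseteq K[J_0,H_f]$. Such choices exist, since the $V_f$ have boundedly many dimension sequences. Take one for which the dimension sequence is least.

Suppose that, for some $J$ and $t$, the $f$ for which $H_f$ is not $t$-strong modulo $J$ form a non-negligible set. Make an exchange for each of them, pass to a non-negligible subset on which the new dimension sequence is constant, and replace $J_0$ by $(J_0,J)$. This contradicts minimality, so $(H_f)$ is a sunflower. Finally, choose $H$ with $J_0\subseteq K[G,H]$ by Lemma~\ref{regularize}.
\end{proof}

\begin{discussion}\label{frames}
For the rest of this section, $S$ is a fiber ring whose prime sequence $G$ is a strong family of length $s$. A \emph{frame} is a family $H$ such that $(G,H)$ is strong. Frames are admissible. We apply Lemmas~\ref{regularize} and~\ref{sunflower} to elements of $S$ of degree at most $d$ by taking homogeneous components of representatives. Thus any frame extends to a frame $H$ such that $K[H]$ contains boundedly many prescribed elements of this kind.

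Let $J$ be a frame, and let $(H_f)_{f\in F}$ and $(H'_g)_{g\in E}$ be sunflowers. Then:
\begin{enumerate}
\item[(S1)] $(J,H_f)$ is admissible for almost all $f\in F$.
\item[(S2)] $(J,H_f,H'_g)$ is admissible for almost all $(f,g)\in F\times E$.
\end{enumerate}
The first statement follows from Theorem~\ref{AHthm}(a). For the second, take $t$ as in that theorem for the length of $(G,J,H_f,H'_g)$. The list $(G,J,H'_g)$ is $t$-strong for almost all $g$. For each such $g$, the list $H_f$ is $t$-strong modulo it for almost all $f$. Now use the uniformity principle.

A set of elements of $S$ of degree at most $d$ is \emph{small} if it lies in $K[H]$ for some frame $H$. By Lemmas~\ref{fiber}(b) and~\ref{regularize}, this holds if and only if its span has bounded dimension. A nonempty finite set $F$ of such elements is \emph{diffuse} if $F\cap K[H]$ is negligible in $F$ for every frame $H$.
\end{discussion}

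Let $k\geq1$ be a constant. Let $P$ be a finite set of pairwise nonassociate prime elements of $S$ of degree at most $d$, and let $w:P\to K^k$ be a map. For a linear functional $a$ on $K^k$, put
$$\supp a=\{p\in P: a(w(p))\neq0\}.$$
For a subspace $\Lambda$ of functionals, let $\supp\Lambda$ be the union of the supports of its elements.

\begin{theorem}\label{key}
Suppose that for each $f\in P$ we are given a functional $a_f\neq0$ with $f\notin\supp a_f$, and a set $V_f$ of elements of $S$ of degree at most $d$, with $|V_f|$ bounded uniformly in $f$. Assume the following.
\begin{enumerate}
\item[$(\dagger)$] If $H$ is admissible, $K[H]$ contains $f$ and $V_f$, and $Z$ is a height two prime of $S$ with $Z\cap K[H]=fK[H]$, then $Z$ does not contain exactly one element of $\supp a_f$.
\end{enumerate}
Then $\supp a$ is small for some functional $a\neq0$.
\end{theorem}

\begin{proof}
Assume that no nonzero functional has small support.

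\smallskip\noindent\emph{Step 1. One diffuse set produces another.}
Let $F\subseteq P$ be diffuse and let $J$ be a frame. Choose a non-negligible $F_1\subseteq F$ for which the span $\Lambda$ of the $a_f$, $f\in F_1$, has least dimension. Then $\Lambda\neq0$, and each proper subspace of $\Lambda$ contains $a_f$ for only a negligible set of $f\in F_1$.

Lemma~\ref{sunflower} gives a non-negligible $F'\subseteq F_1$, a frame $H_0$ extending $J$, and a sunflower $(H_f)_{f\in F'}$ such that $f$ and $V_f$ lie in $A_0[H_f]$, where $A_0=K[H_0]$. After removing a negligible subset of $F'$, we may assume that $f\notin A_0$ and that $(H_0,H_f)$ is admissible for every $f\in F'$. Put
$$E=\supp\Lambda\setminus A_0.$$
This set is nonempty, because $\supp\Lambda$ is not small.

For $f\in F'$, call a height two prime $Z$ \emph{$f$-horizontal} if $Z\cap A_0[H_f]=fA_0[H_f]$. Such a prime meets $A_0$ in $0$, so $Z\cap\supp a_f\subseteq E$. By $(\dagger)$, we can choose a permutation of $Z\cap\supp a_f$ with no fixed point. For each $g\in\supp a_f$ that lies in an $f$-horizontal prime, choose one such prime, and let $h$ be the image of $g$ under its permutation. Let $\cT\subseteq F'\times E\times E$ be the set of triples $(f,g,h)$ obtained in this way. We claim:
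\begin{enumerate}[(i)]
\item The entries of a triple are distinct, and they lie in a height two prime $Z$ with $Z\cap A_0=0$.
\item Each pair $(f,g)$ occurs in at most one triple, and each pair $(f,h)$ in at most $b=d^{s+2}$ triples.
\item Almost every pair $(f,g)\in F'\times E$ occurs in a triple.
\item $E$ is diffuse.
\end{enumerate}

Statement (i) and the first half of (ii) hold by construction. A height two prime containing $f$ and $h$ is minimal over $(f,h)$. By B\'ezout's theorem there are at most $b$ of these, and each contributes at most one $g$. This proves (ii).

For (iii), fix $g\in E$ and choose a frame $(H_0,H')$ with $g\in A_0[H']$. The functionals in $\Lambda$ that kill $w(g)$ form a proper subspace, so $g\in\supp a_f$ for almost all $f$. By (S1), the list $(H_0,H',H_f)$ is admissible for almost all $f$, and then Lemma~\ref{two} gives an $f$-horizontal prime containing $g$. Now use the uniformity principle.

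For (iv), it is enough to show that $E'=E\cap A_0[H']$ is negligible in $E$ for every frame $(H_0,H')$. Fix $h\in E$, and extend $H'$ to $H''$ so that $(H_0,H'')$ is a frame and $h\in A_0[H'']$. For almost all $f$, the list $(H_0,H'',H_f)$ is admissible. For such an $f$ there is no triple $(f,g,h)$ with $g\in E'$: Lemma~\ref{two} would give $Z\cap A_0[H'']=gA_0[H'']$, so that $g$ would divide $h$. Hence the pairs $(f,h)$ that occur with a middle entry in $E'$ are negligible in $F'\times E$. By (ii), the number of triples with middle entry in $E'$ is $o(|F'||E|)$. By (iii), it is at least $|F'||E'|-o(|F'||E|)$. This proves (iv).

\smallskip\noindent\emph{Step 2. The choice of $F$.}
Diffuse subsets of $P$ exist. Indeed, $P$ is not small, so a maximal linearly independent subset has unbounded cardinality, while only boundedly many of its members lie in $K[H]$ for any given frame $H$.

Call a subspace $\Lambda$ \emph{wide} if $\supp\Lambda\setminus K[H]$ is diffuse for some frame $H$. The same then holds for every frame whose algebra contains $K[H]$. A union of two diffuse sets is diffuse, and $\supp(\Lambda+\Lambda')=\supp\Lambda\cup\supp\Lambda'$. So a sum of two wide subspaces is wide. Step 1 shows that wide subspaces exist. Hence there is a wide subspace $\Lambda_0$ that contains all the others.

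Choose a frame $J$ such that $F=\supp\Lambda_0\setminus K[J]$ is diffuse, and carry out Step 1 for this $F$ and $J$. By (iv), $\Lambda\subseteq\Lambda_0$, and so $E\subseteq F$. Since $F'$ is not negligible in $F$,
\begin{equation}\label{sizes}
|E|/|F'|\ \text{ is bounded.}
\end{equation}
We keep these data for the rest of the proof. Call a set of triples \emph{large} if it has at least $\delta|F'||E|$ elements for some constant $\delta>0$.

\smallskip\noindent\emph{Step 3. Putting the entries in general position.}
Lemma~\ref{sunflower} gives a non-negligible $E_1\subseteq E$, a frame $H_1$ extending $H_0$, and a sunflower $(H'_g)_{g\in E_1}$ with $g\in K[H_1,H'_g]$. By (iii), the triples with $g\in E_1$ number at least $\delta|F'||E|$ for some constant $\delta>0$. By (ii), the elements $h$ that end at least $\delta|F'|/2$ of these triples form a non-negligible subset of $E$. Apply Lemma~\ref{sunflower} to that subset. We obtain a non-negligible subset $E_2$ of it, a frame $H_2$ extending $H_1$, and a sunflower $(H''_h)_{h\in E_2}$ with $h\in K[H_2,H''_h]$. Put $A=K[H_2]$.

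The set $\cT\cap(F'\times E_1\times E_2)$ is large. Discard from it the triples that have an entry in $A$, and those for which
$$(H_2,H_f,H'_g)\quad\text{or}\quad(H_2,H_f,H''_h)$$
is not admissible. Since $F$ and $E$ are diffuse, (S2) and (ii) show that only $o(|F'||E|)$ triples are lost. So the remaining set $\cT_1$ is large.

Let $(f,g,h)\in\cT_1$, with $Z$ as in (i). Apply Lemma~\ref{two} over $A_0$ to $f\in A_0[H_f]$ and $g\in K[H_2,H'_g]$. It shows that $Z\cap A[H'_g]=gA[H'_g]$. As $g\notin A$, we get $Z\cap A=0$.

\smallskip\noindent\emph{Step 4. Most triples give linear relations.}
Let $K'$ be an algebraic closure of $\fr(A)$, and let $S'=S\otimes_AK'$. This is a fiber ring over $K'$ by Remark~\ref{basechange}. It is integral over the localization $S\otimes_A\fr(A)$, and both rings are affine domains over fields. So a prime of $S'$ has the same height as its contraction to $S$.

For each triple in $\cT_1$, choose a prime $Z'$ of $S'$ lying over $Z$. Factor $f$, $g$ and $h$ in the polynomial rings $K'[H_f]$, $K'[H'_g]$ and $K'[H''_h]$. By Lemma~\ref{fiber}, each has at most $d$ factors, and these are prime in $S'$. Choose factors $f',g',h'$ that lie in $Z'$. Comparing heights gives $f'S'\cap S=fS$, and likewise for $g'$ and $h'$. In particular $f',g',h'$ are pairwise nonassociate, and they determine $f,g,h$.

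Since $K'$ is algebraically closed, $K'[H_f]/(f')\otimes_{K'}K'[H'_g]/(g')$ is a domain. By Lemma~\ref{fiber}(c), the ideal $(f',g')S'$ is a prime of height two, so it equals $Z'$. In the same way $(f',h')S'=Z'$. By Lemma~\ref{fiber}(d),
$$h'=\alpha g'+\beta f',\qquad \deg\alpha g'\leq\deg h',\quad\deg\beta f'\leq\deg h'.$$
Neither $\alpha$ nor $\beta$ is $0$. Thus $\deg g'\leq\deg h'$, and by symmetry equality holds. So $\alpha$ is a scalar and $\deg f'\leq\deg g'$. Call the triple \emph{linear} if $\deg f'=\deg g'$. In that case $\beta$ is a scalar too, and $f',g',h'$ are linearly dependent over $K'$.

We show that few triples are not linear. For such a triple, $(H_2,H'_g,H''_h)$ is not admissible. Otherwise the argument above would give $Z'=(g',h')S'$, and by Lemma~\ref{fiber}(d) this ideal has no nonzero element of degree less than $\deg g'$. By (S2), only $o(|E|^2)$ pairs $(g,h)$ can therefore occur.

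Fix one such pair, and choose a frame $(H_2,H)$ with $g,h\in A[H]$. There are at most $d^2$ possibilities for $(g',h')$, and they lie in $K'[H]$. The element $f'$ divides $h'-\alpha g'\neq0$, so it lies in $K'[H]$ as well. By Lemma~\ref{pencil}, there are boundedly many possibilities for $f'$, and hence for $f$. By the uniformity principle the bound is uniform in $(g,h)$. So the number of triples that are not linear is $o(|E|^2)$, which is $o(|F'||E|)$ by \eqref{sizes}. Hence the set of linear triples is large.

\smallskip\noindent\emph{Step 5. The contradiction.}
Let $F''$ consist of the $\min(|F'|,|E|)$ elements of $F'$ that begin the most linear triples. By \eqref{sizes}, at least $\delta'|E|^2$ linear triples begin in $F''$, for some constant $\delta'>0$. Regard the corresponding $f',g',h'$ as points of the projective space of the $K'$-vector space $S'$. At most $2d|E|$ points occur, and by (ii) Lemma~\ref{SG} applies. We obtain a non-negligible set $E^*\subseteq E$ and a prime factor $g'$ of each $g\in E^*$, such that these $g'$ span a $K'$-space of bounded dimension.

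Choose boundedly many of the $g'$ that span this space, and a frame $(H_2,H)$ such that the corresponding elements $g$ lie in $A[H]$. The chosen $g'$ lie in $K'[H]$ by Lemma~\ref{fiber}(c), and hence $g'\in K'[H]$ for every $g\in E^*$. Since $K'[H]$ is integral over $\fr(A)[H]$, each $g'$ divides a nonzero element of $A[H]$. That element lies in $g'S'\cap S=gS$, so $g\in A[H]$ by Lemma~\ref{fiber}(c). Thus $E^*\subseteq A[H]$, which contradicts (iv).
\end{proof}

\section{The proof of the main theorems A, B and C}\label{proofs}

\begin{proof}[Proof of Theorem C]
We fix $d$ and use induction on $k$, for all $n$ at once. If $k=1$, take $L'=L$. Let $k\geq2$, and suppose that no value of $C(k,n,d)$ works. For each $i\in\mathbb N$ choose a counterexample to the value $i$, and adopt the conventions of Discussion~\ref{ultra}. It suffices to find a subfield $L'$ of bounded size as in the statement.

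We first pass to a fiber ring. By Lemma~\ref{regularize}, there is a strong family $G$, of length $s$, such that $K[G]$ contains the given equations and the polynomials that generate $L$. By Theorem~\ref{AHthm}(c), the ideal of $X$ is $\mathfrak qR$ for a prime $\mathfrak q$ of $K[G]$. Put $L_0=\fr(K[G]/\mathfrak q)$, so that $L\subseteq L_0\subseteq K(X)$. Let $K'$ be an algebraic closure of $L_0$, and let
$$S=R\otimes_{K[G]}K'.$$
This is a fiber ring over $K'$, and $G$ is still strong over $K'$. Since $R$ is free over $K[G]$, the ring $R/\mathfrak qR$ embeds in $S$. The field $M=\fr(S)$ is algebraic over $K(X)$, and
$$\Omega_{M/K'}=M\otimes_{K(X)}\Omega_{K(X)/L_0}.$$
So the $\omega_i$ are linearly dependent in $\Omega_{M/K'}$.

Every nonzero element of $S$ of degree at most $d$ lies in $K'[H]$ for some frame $H$. By Lemma~\ref{fiber}, it is a scalar times a product of primes of degree at most $d$. By the uniformity principle this holds simultaneously for all the polynomials used to write the $\omega_i$. Therefore, in $\Omega_{M/K'}$,
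$$\omega_i=\sum_{p\in P}w_i(p)\,\frac{dp}{p},$$
where $P$ is a finite set of pairwise nonassociate primes of $S$ of degree at most $d$, and each $w(p)=(w_1(p),\dots,w_k(p))$ is a nonzero vector in $K^k$. Each $p\in P$ divides in $S$ a nonzero element that comes from a polynomial of degree at most $d$ in $R$. For a functional $a$ on $(K')^k$, put
$$\omega^a=\sum_{p\in P}a(w(p))\,\frac{dp}{p},$$
which is the linear combination of the $\omega_i$ given by $a$.

Next we verify the hypotheses of Theorem~\ref{key} over $K'$. Let $f\in P$. Choose a basis $a_1,\dots,a_k$ of the functionals such that $a_1(w(f))\neq0$ and $a_2,\dots,a_k$ kill $w(f)$. The irreducible variety $X_f=\Spec S/fS$ is defined by $s+1$ polynomials of degree at most $d$. Apply Lemma~\ref{residue}(b) to the discrete valuation ring $S_{fS}$. It shows that the restrictions of $\omega^{a_2},\dots,\omega^{a_k}$ to $X_f$ are linearly dependent in $\Omega_{K'(X_f)/K'}$. By the induction hypothesis, there are a functional $a_f\neq0$ that kills $w(f)$ and a set $V_f$ of at most $C(k-1,s+1,d)$ elements of degree at most $d$ such that
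$$\omega^{a_f}|_{X_f}=0\quad\text{in }\ \Omega_{K'(X_f)/K'(V_f)}.$$

Let $H$ and $Z$ be as in $(\dagger)$, and put $L_1=\fr(K'[H]/(f))\subseteq K'(X_f)$. This field contains $K'(V_f)$. Let $D$ be the localization of the normalization of $S/fS$ at a prime over the height one prime $Z/fS$, and let $v$ be its valuation. Since $Z\cap K'[H]=fK'[H]$, the ring $D$ contains $L_1$. By Lemma~\ref{residue}(a),
$$\sum_{p\in\supp a_f}a_f(w(p))\,v(p)=0.$$
A term of this sum is nonzero exactly when $p\in Z$. There cannot be just one such term, so $(\dagger)$ holds.

Theorem~\ref{key} now gives $a\neq0$ such that $\supp a$ spans a $K'$-space of bounded dimension. The equations $a(w(p))=0$, for $p\notin\supp a$, have coefficients in $K$. So we may take $a$ to be defined over $K$.

It remains to return from $S$ to $X$. Choose boundedly many elements of $\supp a$ with the same span. For each of them, choose a polynomial of degree at most $d$ in $R$ whose image in $S$ is a nonzero multiple of it. By Lemma~\ref{regularize} over $K$, these polynomials lie in $K[G,H]$ for a strong family $(G,H)$. By Lemma~\ref{fiber}(c), the chosen elements lie in $K'[H]$, and so all of $\supp a$ does. Thus $\omega^a=0$ in $\Omega_{M/K'(H)}$.

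Let $L'\subseteq K(X)$ be the subfield generated by $G$ and $H$, which has bounded size. The field $K'(H)$ is algebraic over $L'$, so
$$\Omega_{M/K'(H)}=M\otimes_{K(X)}\Omega_{K(X)/L'}.$$
Hence the combination of the $\omega_i$ given by $a$ is $0$ in $\Omega_{K(X)/L'}$, as required.
\end{proof}

We make no further use of the ultrafilter.

\begin{proof}[Proof of Theorem B]
Let $A$ be generated by a prime sequence. Write $\rho(A)$ for the dimension of the $Q$-span of $W$ in $\Omega_{Q/\fr(A)}$. We first note that $W_A$ is the kernel of $W\to\Omega_{Q/\fr(A)}$. It is clearly contained in the kernel. Conversely, if $p\in P\setminus A$, then $pR\cap A=0$ by Lemma~\ref{fiber}(c). So $R_{pR}$ contains $\fr(A)$, and by Lemma~\ref{residue}(a) every form in the kernel has $\lambda_p=0$. In particular $\rho(A)\leq\dim W/W_A$, and we seek an $A$ for which equality holds.

Suppose that $A$ has $n$ generators, of degree at most $d$, and put $\rho=\rho(A)$. We claim that there is an $A'\supseteq A$, generated by an $\mathrm{R}_\eta$-sequence of forms of degree at most $d$ whose length is bounded in terms of $n,r,d,\eta$, such that
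$$\rho(A')<\rho\qquad\text{or}\qquad\dim W/W_{A'}\leq\rho.$$

Choose $\omega_1,\dots,\omega_\rho\in W$ that are independent in $\Omega_{Q/\fr(A)}$. For $\omega\in W$, apply Theorem C to $\omega,\omega_1,\dots,\omega_\rho$, with $X=\mathbb A^N_K$ and $L=\fr(A)$. By Theorem~\ref{AHthm}(b), there is an algebra $A_\omega\supseteq A$ of the required kind that contains the generators of the resulting field $L'$. Then some nontrivial combination $\alpha_0\omega+\sum_i\alpha_i\omega_i$ lies in $W_{A_\omega}$.

If $\alpha_0=0$ for some $\omega$, then $\rho(A_\omega)<\rho$. Otherwise $W$ is the union of the subspaces
$$K\omega_1+\cdots+K\omega_\rho+W_{A_\omega},\qquad\omega\in W.$$
There are only finitely many of these, because $W_{A_\omega}$ depends only on $P\cap A_\omega$. As $K$ is infinite, one of them equals $W$. This proves the claim.

Now start from $A=K$, for which $\rho\leq r$, and apply the claim repeatedly. Within $r+1$ steps we reach a step at which $\rho$ does not drop, and there $\dim W/W_{A'}\leq\rho(A')$. The number of generators of this $A'$ is bounded in terms of $r$, $d$ and $\eta$.
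\end{proof}

\begin{proof}[Proof of Theorem A]
Let $W$ be the $K$-span of the forms $dT_i/T_i$. In characteristic $0$, for any subfield $L\supseteq K$ of $Q$, the transcendence degree of $L(T_1,\dots,T_m)$ over $L$ is the dimension of the span of these forms in $\Omega_{Q/L}$. So Theorem B applies. Let $A$ be the algebra it provides, and put $L=\fr(A)$. The $T_i$ have transcendence degree $\dim W/W_A$ over $L$.

This number is the rank of the matrix $(e_i(p))$ with columns $p\in P\setminus A$. That rank is also the transcendence degree over $L$ of the $\wT_i$, which are monomials in the $y_p$ up to factors in $L^*$. Thus $L[\wT_1,\dots,\wT_m]\to L[T_1,\dots,T_m]$ is a surjection of affine domains of the same dimension, and so it is an isomorphism. It restricts to the isomorphism in the statement.
\end{proof}

\begin{proof}[Proof of Corollary A]
By Theorem A, the $T_i$ and the $\wT_i$ satisfy the same relations over $K$. In case (a), they therefore have the same image closure $Y$ in the torus. For $p\in P\setminus A$, scaling $y_p$ shows that $Y$ is stable under the subgroup $\{(t^{e_1(p)},\dots,t^{e_m(p)}):t\in K^*\}$. This subgroup is infinite, so there is no such $p$.

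In case (b) we have $\sum_i\wT_i=0$. The terms with a given monomial in the $y_p$ must sum to $0$, so all the $\wT_i$ have the same monomial. Since the $T_i$ have no common factor, that monomial is $1$.

Finally, the elements of $A$ of degree at most $d$ are spanned by the monomials of degree at most $d$ in its generators.
\end{proof}

\begin{proof}[Proof of Corollary B]
The classes of the forms $dp/p$, $p\in P$, are a basis of $H^1(U,\mathbb C)$. A wedge product of such forms has logarithmic poles on a normal crossings compactification of $U$. By Deligne's theorem \cite[3.2.13--14]{De}, global forms with logarithmic poles inject into the cohomology of $U$. So the $k$ logarithmic forms that represent the given classes have wedge product $0$. Their span $W$ satisfies the hypothesis of Theorem B with $r=k-1$. Hence $\dim W/W_A\leq k-1$, and $W_A\neq0$.
\end{proof}

\end{document}
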